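\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sleep}{\mathfrak{s}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Sharp asymptotics for the critical density \\ of activated random walks at small sleep rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, as the sleep rate $\lambda$ tends to zero, the critical density of symmetric activated random walks is asymptotic to $\kappa\sqrt\lambda$ on $\Z$ and to $\frac1\pi\lambda\log\frac1\lambda$ on $\Z^2$. The constant $\kappa\in(0.9,1.8)$ is the density of a system of activated Brownian motions. We also show that a stationary segment of length $n$ holds $\zeta_c n+O(n^{1/2+\epsilon})$ walks.
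\end{abstract}

\section{Introduction}

In the Activated Random Walk (ARW) model on $\Z^d$, each walk is either active or sleeping. An active walk jumps at rate one to a uniformly chosen neighbor, and it falls asleep at rate $\lambda$ when alone at its site. A sleeping walk does not move until another walk steps on its site and wakes it up.

The long-time behavior depends on the density of walks. Below a critical value $\zeta_c=\zeta_c(\lambda)$ every site is eventually at rest, and above it activity never stops. This value is the same for all ergodic initial distributions of active walks~\cite{RSZ19}.

The behavior of $\zeta_c$ at small $\lambda$ has been studied since~\cite{DRS10}. For $d=1$, positivity was proved in~\cite{RS12}, and it was shown in~\cite{BGH18} that $\zeta_c\to0$ as $\lambda\to0$. Asselah, Rolla and Schapira~\cite{ARS22} then found the order of magnitude: $c\sqrt\lambda\le\zeta_c\le C\sqrt\lambda$ for small $\lambda$. That $\zeta_c\to0$ was proved in~\cite{ST18} for $d\ge3$, and in~\cite{FG24,Hu22} for $d=2$. In the latter case, \cite{AFG24} predicted the order $\lambda\log\frac1\lambda$ and obtained $\zeta_c=O(\lambda\log^a\frac1\lambda)$ for some $a$. Kaufman and Meisel~\cite[Lemma~4]{KM25} proved that in every dimension
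\begin{equation}\label{eq:q}
\zeta_c(\lambda)\ge q(\lambda),
\end{equation}
where $q(\lambda)$ is the probability that a lone walk falls asleep at its starting point, and they showed that this bound is asymptotically sharp for $d\ge3$. For $d=1$ it gives $\liminf\zeta_c/\sqrt\lambda\ge1/\sqrt2$. For $d=2$ it gives a lower bound of the predicted order, and they note that a matching upper bound is missing. Finally, for $d=1$, $\zeta_c$ was identified with the stationary density of the driven-dissipative chain in~\cite{HJJ24}, with another proof in~\cite{For25}.

Our main result sharpens the theorem of~\cite{ARS22} to an asymptotic equivalence. The constant comes from the following system. Take $k$ independent standard Brownian motions on $[0,\infty)$, started and reflected at $0$, and cut each trajectory into \emph{runs} of independent exponential durations with mean one. Initially all $k$ walks are active. At each step, the active walk with the smallest label performs its next run, wakes up the sleeping walks in the interval that it sweeps, and falls asleep. Let $\RR_k$ be the supremum of the points ever visited.

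\begin{theorem}\label{thm:main}
As $k\to\infty$, $k/\RR_k$ converges in probability to a constant $\kappa$. For $d=1$,
\[
\zeta_c(\lambda)=\kappa\sqrt\lambda\,\big(1+O(\lambda^{1/20})\big)\qquad\text{as }\lambda\to0 .
\]
Moreover, $2\sqrt2/\pi\le\kappa<1.8$.
\end{theorem}

In particular, \eqref{eq:q} is not sharp for $d=1$. We do not have a closed formula for $\kappa$, and we make no claim that the exponent $1/20$ is optimal.

To exchange the limits of small sleep rate and large volume, we need a finite-volume estimate which is uniform in $\lambda$. Place one active walk at each site of a finite set $V$, remove walks when they leave $V$, and let $S(V)$ be the number of walks that remain at the end. The final configuration is a sample of the stationary law of the driven-dissipative chain~\cite{LL24}. Write $S_n=S(\{1,\dots,n\})$ and $\theta=\min\{\sqrt\lambda,1\}$.

\begin{theorem}\label{thm:quant}
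Let $d=1$. For all $\epsilon,p>0$ there is a constant $C$ such that, for all $\lambda>0$ and $n\ge1$,
\[
\Pb\Big(|S_n-\zeta_c n|>n^\epsilon\sqrt{1+\theta n}\Big)\le Cn^{-p}.
\]
\end{theorem}

This is new even for fixed $\lambda$, where exponential bounds were known for deviations of order $n$~\cite{HJJ24}. Johnson, Junge and Meisel~\cite[\S1.4]{JJM26} define the fluctuation exponent of $|S_n-\zeta_cn|$ and point out that no bound strictly below $1$ is available. Theorem~\ref{thm:quant} bounds it by $\frac12$. We do not prove the stronger conjecture of hyperuniformity~\cite{LS24}.

One of our tools works on any graph, and it settles the last remaining dimension.

\begin{theorem}\label{thm:two}
For $d=2$, as $\lambda\to0$,
\[
\zeta_c(\lambda)=\frac{\lambda}{\pi}\log\frac1\lambda\,\Bigg(1+O\bigg(\sqrt{\frac{\log\log(1/\lambda)}{\log(1/\lambda)}}\bigg)\Bigg).
\]
\end{theorem}

That tool, proved in \S\ref{sec:det}, bounds the probability of each final configuration by a ratio of determinants. The idea of fixing the final set of sleeping walks comes from~\cite{FG24}. We also use the weak stabilization of~\cite{ST18}, excursions as in~\cite{KM25}, early awakening as in~\cite{HJJM25}, and the product of Green functions familiar from Wilson's algorithm~\cite{Wil96}.

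Theorem~\ref{thm:quant} is proved in \S\ref{sec:conc}. We encode odometers as paths in a variant of the layer percolation of Hoffman, Johnson and Junge~\cite{HJJ24}, to whom this encoding and its superadditivity are due. The passage from concentration to a rate of convergence follows a scheme from first-passage percolation~\cite{Kes93,Ale97}. The new step is a way of repairing an optimal path after a block of sites has been resampled. The cost of the repair is governed by the fluctuation exponent itself, so the estimate improves under iteration, from $1$ down to $\frac12$.

In \S\ref{sec:limit} we couple the walks with Brownian motions and obtain the limit in Theorem~\ref{thm:main}. The bounds on $\kappa$ are proved in \S\ref{sec:kappa}, and Theorem~\ref{thm:two} in \S\ref{sec:two}.

\section{Definitions and main tools}\label{sec:def}

This section collects the standard facts that we use. The survey~\cite{Rol20} has more details.

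\subsubsection*{Stacks of instructions}

Let $V$ be a finite set and $P$ a sub-stochastic matrix on $V$ such that $\Delta=I-P$ is invertible. The mass missing from a row of $P$ is the probability of exiting $V$. Besides simple random walk on subsets of $\Z^d$, we will use the \emph{reflecting segment} of length $n$. This is $\{1,\dots,n\}$, with jumps from $n$ to $n+1$ replaced by jumps from $n$ to $n$.

Each site $x$ carries independent instructions $\xi_x(1),\xi_x(2),\dots$. An instruction is the sleep instruction $\sleep$ with probability $\frac{\lambda}{1+\lambda}$, and otherwise a jump sampled from $P(x,\cdot)$. To \emph{topple} $x$ is to apply its first unused instruction to a walk at $x$, and this is \emph{legal} if $x$ holds an active walk. A sleep instruction has no effect unless the walk is alone.

By the \emph{Abelian property}, all legal sequences of topplings that leave no active walk in $V$ have the same \emph{odometer} $m$, which counts topplings at each site. They also leave the same set $\eta\subseteq V$ of sites with a sleeping walk. Whenever we reveal instructions one at a time and stop, the unused ones are again independent with the original law. Initial configurations $\sigma\in\N^V$, where $\N=\{0,1,\dots\}$, consist of active walks.

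\subsubsection*{Least action}

Given $u\in\N^V$, consider the first $u(y)$ instructions at each site $y$. Let $h_u(x)$ be $\sigma(x)$, plus the number of these that are jumps to $x$, minus the number that are jumps from $x$. We call $u$ a \emph{supersolution} if
\[
h_u(x)\le\1\{u(x)\ge1,\ \xi_x(u(x))=\sleep\}\qquad\text{for all }x\in V .
\]
Negative values of $h_u$ are allowed. The odometer $m$ is a supersolution, with $h_m=\1_\eta$.

\begin{lemma}\label{lem:lap}
Every supersolution satisfies $u\ge m$.
\end{lemma}

\begin{proof}
Suppose that a legal sequence with odometer $w\le u$ is about to topple a site $x$ with $w(x)=u(x)$. Then $1\le h_w(x)\le h_u(x)$, so $x$ holds exactly one walk and the last instruction used at $x$ was $\sleep$. No walk has left $x$ since then. Hence this walk was alone at that time and has not been visited since. It is therefore asleep, and the toppling is not legal.
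\end{proof}

The next lemma is known, see for instance~\cite{For25}.

\begin{lemma}\label{lem:dom}
If $\sigma\le\1_V$, then $|\eta|$ is stochastically dominated by $S(V)$.
\end{lemma}

\begin{proof}
From each site with $\sigma(x)=0$ in turn, follow the stacks until exiting $V$, passing over sleep instructions. Let $w$ count the instructions used, and let $m'$ be the odometer of $\sigma$ for the remaining instructions. Then $w+m'$ is a supersolution for $\1_V$. So it has at least as many exits as the odometer of $\1_V$.
\end{proof}

\subsubsection*{Finite volume and the critical density}

Start the ARW on $\Z^d$ from an i.i.d.\ configuration. If the expected number of walks that exit the box $V_r=\{-r,\dots,r\}^d$ during its stabilization is not $o(|V_r|)$, then the system stays active, see~\cite{RT18} or~\cite[Theorem~2.11]{Rol20}. Taking Bernoulli configurations and using Lemma~\ref{lem:dom}, we get
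\begin{equation}\label{eq:crit}
\zeta_c\le\liminf_{r\to\infty}\frac{\E S(V_r)}{|V_r|}\qquad\text{whenever the right side is less than }1 .
\end{equation}
For $d=1$ and every $\lambda>0$, it is proved in~\cite[Theorem~1.1]{HJJ24} and~\cite[Theorem~2]{For25} that
\begin{equation}\label{eq:dd}
\E S_n/n\longrightarrow\zeta_c .
\end{equation}

\section{Determinant estimate}\label{sec:det}

For $U\subseteq V$, let $\Delta_U$ be the restriction of $\Delta$ to $U\times U$, and let $G_U=\Delta_U^{-1}$. We write $G_V|_A$ for the restriction of $G_V$ to $A\times A$. By Jacobi's identity, $\det(G_V|_A)=\det\Delta_{V\setminus A}/\det\Delta_V$.

\begin{proposition}\label{prop:det}
For every $\sigma\in\N^V$ and $A\subseteq V$,
\begin{equation}\label{eq:det1}
\Pb(\eta=A)\le\lambda^{|A|}\det(G_V|_A).
\end{equation}
If $\sigma=\1_V$, then
\begin{equation}\label{eq:det2}
\Pb(\eta=A)\le\frac{\lambda^{|A|}\det(G_V|_A)}{\det(I+\lambda G_{V\setminus A})}.
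\end{equation}
\end{proposition}

Let $\Pb_U$ denote the model with sleep rate $\lambda$ on $U$ and $0$ elsewhere. We first compare $\Pb=\Pb_V$ with $\Pb_A$, one site at a time, and then bound $\Pb_A(\eta=A)$.

\subsubsection*{Removing sleep instructions outside $A$}

Let $U\supseteq A$ and $b\notin U$. Under $\Pb_U$, topple $b$ only when no other site has an active walk. Call a toppling of $b$ a \emph{trial} if $b$ holds exactly one walk, and let $T$ be the number of trials. The last toppling of $b$ is always a trial.

Now insert sleep instructions at $b$. They matter only if one comes just before a trial, and in that case the process ends with $b\in\eta$. Hence, with $w=(1+\lambda)^{-1}$,
\begin{equation}\label{eq:trials}
\Pb_{U\cup\{b\}}(\eta=A)=\E_U\big[w^T\,\1_{\eta=A}\big].
\end{equation}
In particular, $\Pb(\eta=A)\le\Pb_A(\eta=A)$.

Suppose now that $\sigma=\1_V$, so $T\ge1$. Set $f_j=\Pb_U(T=j,\,\eta=A)$. Let $p$ be the probability that a walk started at $b$ returns to $b$ before it meets $A$, exits $V$, or reads a sleep instruction. We claim that
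\[
f_{j+1}\ge p f_j\qquad\text{for }j\ge1 .
\]
Condition on the process up to the beginning of the $j$-th trial. The configuration $\chi$ at that time has one active walk at $b$, and all other walks are asleep. Let $E$ be the event that the stabilization of $\chi$ topples $b$ exactly once and ends in $A$. This is the event $\{T=j,\,\eta=A\}$.

Follow the walk at $b$. With probability $p$ it returns as described above. The configuration is then $\chi'$, which differs from $\chi$ only in that some walks outside $A$ are awake. Suppose that the unused instructions belong to $E$. The stabilization of $\chi$ with these instructions wakes up every walk outside $A$ anyway, since those sites end up empty. So the same topplings are legal for $\chi'$ and also end in $A$. Altogether $b$ has been toppled twice. By the Abelian property, $T=j+1$ and $\eta=A$, which proves the claim.

Thus $f_j=\sum_{i\le j}d_i\,p^{j-i}$, where $d_1=f_1$ and $d_i=f_i-pf_{i-1}\ge0$. Therefore
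\[
\sum_j w^jf_j=\sum_i\frac{d_iw^i}{1-pw}\le\frac{w(1-p)}{1-pw}\sum_jf_j=\frac{\Pb_U(\eta=A)}{1+\lambda/(1-p)} .
\]
Let $M_U$ be the restriction of $\Delta+\lambda\operatorname{diag}(\1_U)$ to $V\setminus A$. Then $1/(1-p)=M_U^{-1}(b,b)$, so the last denominator equals $\det M_{U\cup\{b\}}/\det M_U$. Using~\eqref{eq:trials} for the sites of $V\setminus A$ in succession, we get
\[
\Pb(\eta=A)\le\frac{\det M_A}{\det M_V}\,\Pb_A(\eta=A)=\frac{\Pb_A(\eta=A)}{\det(I+\lambda G_{V\setminus A})} .
\]

\subsubsection*{Counting balanced odometers}

It remains to prove~\eqref{eq:det1} for $\Pb_A$. First topple occupied sites outside $A$, and sites of $A$ with two or more walks, for as long as possible. No walk falls asleep in this stage. If a site of $A$ is empty afterwards, there are too few walks to have $\eta=A$. We may thus assume that $\sigma=\1_A$.

Write $A=\{a_1,\dots,a_k\}$ and $U_i=V\setminus\{a_1,\dots,a_{i-1}\}$. For $i=1,\dots,k$ in turn, send a token from $a_i$ along the unused instructions. It passes over sleep instructions, and it is killed if it leaves $U_i$. Before it is killed, we may choose to stop it at any sleep instruction that it reads at $a_i$. Let $Q$ be the number of sequences of choices for which all $k$ tokens are stopped.

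Given the previous choices, the $i$-th token offers $\lambda G_{U_i}(a_i,a_i)$ choices on average. By Cramer's rule,
\[
\E Q=\prod_{i=1}^k\lambda\,\frac{\det\Delta_{U_i\setminus\{a_i\}}}{\det\Delta_{U_i}}=\lambda^k\det(G_V|_A).
\]

We finish by checking that $\eta=A$ implies $Q\ge1$. On this event, the instructions counted by $m$ contain no exit, and they are \emph{balanced}: each site has as many incoming as outgoing jumps. Also, the last one at each $a_i$ is $\sleep$. Choose this instruction for the $i$-th token.

Suppose that the instructions of $m$ left by the first $i-1$ tokens are balanced and that none of them is at $a_1,\dots,a_{i-1}$. Then none of them leads out of $U_i$. By balance, the $i$-th token finds one of these jumps whenever it is away from $a_i$. The chosen instruction is still unused, since it comes after all the jumps of $m$ at $a_i$. So the token stays within $m$ until it reads that instruction. Its trajectory is closed, so the supposition holds for $i+1$. This proves Proposition~\ref{prop:det}.

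\subsubsection*{The reflecting segment}

Here $G_V(x,y)=2\min\{x,y\}$. For $0=a_0<a_1<\dots<a_k\le n$ we get $\det(G_V|_A)=\prod_i2(a_i-a_{i-1})$. Summing~\eqref{eq:det1} over $A$,
\begin{equation}\label{eq:tail}
\Pb(|\eta|=k)\le(2\lambda)^k\binom{n+k}{2k}\le\frac{\big(2\lambda(n+1)^2\big)^k}{(2k)!}\le\Big(\frac{4n\sqrt\lambda}{k}\Big)^{2k}.
\end{equation}

\section{Proof of concentration}\label{sec:conc}

In this section $d=1$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $p$, it fails with probability at most $C_pn^{-p}$. Constants may depend on the exponents $\alpha$ and $\epsilon$ below, but on no other parameter, and in particular not on $\lambda$. An intersection of polynomially many such events holds w.o.p. We always take $n$ large and $\epsilon$ small.

\subsubsection*{Paths}

Extend each stack $\xi_x$, $x\ge1$, to indices in $\Z$. We let $\xi_x(0)$ be a jump to the left, and sample the negative indices independently with the usual law. Let $\F_x$ be the $\sigma$-field of the stacks at sites $1,\dots,x$.

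Let $\sL_x,\sR_x\colon\Z\to\Z$ vanish at $0$ and increase by one from $u-1$ to $u$ when $\xi_x(u)$ is a jump to the left or to the right, respectively. Set
\[
\tau_x(\ell)=\min\{u:\sL_x(u)=\ell\},\qquad r_x(\ell)=\sR_x(\tau_x(\ell)).
\]
The pieces of $\xi_x$ between consecutive values of $\tau_x$ are i.i.d. So $r_x$ is a two-sided random walk with $r_x(0)=0$, whose increments are geometric on $\N$ with mean one.

A \emph{cell} is a pair $(\ell,s)\in\Z^2$, with \emph{column} $\ell$ and \emph{row} $s$. Given a configuration $\sigma$, a \emph{$\sigma$-path} on $[x,y]$ is a sequence of cells $(\ell_z,s_z)_{x\le z\le y}$ such that, for each $z\in(x,y]$, some $u_z\in\Z$ satisfies
\begin{equation}\label{eq:step}
\sL_z(u_z)=\ell_{z-1},\qquad \ell_z=\sR_z(u_z)+s_z,\qquad s_z-s_{z-1}+\sigma(z)\le\1\{\xi_z(u_z)=\sleep\}.
\end{equation}
We refer to $z$ as time. The column $\ell_z$ counts the jumps from $z+1$ to $z$, and the row $s_z$ is the net flow across this edge. The inequality in~\eqref{eq:step} is then the supersolution condition at $z$. We call its left side the \emph{gain} of the step, and the gain of a path is the sum over its steps.

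A step gains at most one, and a step with zero gain is always available. A path remains a path if we raise the row of its first cell. Finally, if $\ell_x\ge0$ and all rows are non-negative, then by induction all $\ell_z$ and $u_z$ are non-negative.

\begin{lemma}\label{lem:shift}
Fix $x$, $\sigma$ and $(a,b)\in\Z^2$. There are stacks $(\tilde\xi_z)_{z>x}$ with the same law as $(\xi_z)_{z>x}$, and a bijection from the $\sigma$-paths of $\xi$ to the $0$-paths of $\tilde\xi$ started at time $x$. It translates the first cell by $-(a,b)$ and preserves the gain of each step.
\end{lemma}

\begin{proof}
Starting from $(a_x,b_x)=(a,b)$, define $b_z=b_{z-1}-\sigma(z)$ and $a_z=r_z(a_{z-1})+b_z$. Let $\tilde\xi_z=\xi_z(\tau_z(a_{z-1})+\cdot)$. Since $a_{z-1}$ is $\F_{z-1}$-measurable, $\tilde\xi$ has the right law. By~\eqref{eq:step}, the map $(\ell_z,s_z)\mapsto(\ell_z-a_z,s_z-b_z)$ has the stated properties.
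\end{proof}

Let $Y_N$ be the maximal gain of a $0$-path on $[0,N]$ started from $(0,0)$. Let $X_N\le Y_N$ be the maximum over those paths whose rows are all non-negative. By Lemma~\ref{lem:shift}, the corresponding maxima for any other starting cell, starting time and $\sigma$ have the same laws. Concatenating paths shows that $\E Y_N$ is superadditive, so we can define
\[
\rho=\lim_{N\to\infty}\frac{\E Y_N}{N}=\sup_N\frac{\E Y_N}N\in[0,1].
\]

\begin{lemma}\label{lem:X}
We have $X_N\ge k$ if and only if no walk exits the reflecting segment of length $N$ when $k\delta_N$ is stabilized.
\end{lemma}

\begin{proof}
Take a path with non-negative rows and $s_N\ge k$. Then $u\ge0$, and $h_u(z)=s_z-s_{z-1}$ for $z<N$, while $h_u(N)=k-s_{N-1}\le s_N-s_{N-1}$. So $u$ is a supersolution with $\sL_1(u_1)=0$, and Lemma~\ref{lem:lap} shows that no walk exits. Conversely, if no walk exits, then $u=m$ defines such a path, with $s_z=|\eta\cap[1,z]|$.
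\end{proof}

Define $\gamma>0$ by $\cosh\gamma=1+\lambda$. The function $x\mapsto\cosh(\gamma(N+\frac12-x))$ is harmonic for the walk on the reflecting segment killed at rate $\lambda$. Hence Lemma~\ref{lem:X} with $k=1$ gives
\begin{equation}\label{eq:one}
\Pb(X_N=0)=\frac{\cosh(\gamma/2)}{\cosh((N+\frac12)\gamma)}\le\frac1{\cosh(N\gamma)}\le\frac1{1+\lambda N^2}.
\end{equation}

\subsubsection*{Preliminary bounds}

The next lemma says that the row of a path is approximately its speed.

\begin{lemma}\label{lem:col}
W.o.p., the following holds for all integers $x,t,W,s_-,s_+$ with $0\le x<x+t\le n$ and $t\log^2n\le W\le n^4$. If a path on $[x,x+t]$ has all its rows in $[s_-,s_+]$, and $|\ell_x|+t(|s_-|+|s_+|+2)\le W$, then
\[
ts_--\sqrt{tW}\log n\le\ell_{x+t}-\ell_x\le t(s_++1)+\sqrt{tW}\log n .
\]
\end{lemma}

\begin{proof}
For a cell $(\ell,s)$, let $\Gamma_x(\ell,s)=\ell$ and $\Gamma_z=r_z(\Gamma_{z-1})+s$. Since $r_z(\ell_{z-1})\le\sR_z(u_z)\le r_z(\ell_{z-1}+1)$, induction gives
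\[
\Gamma_z(\ell_x,s_-)\le\ell_z\le\Gamma_z(\ell_x+1,s_++1)-1 .
\]
It is therefore enough to control $\Gamma(\ell,s)$ for one cell with $|\ell|+t|s|\le W$.

The process $\Gamma_z-\ell-(z-x)s$ is a martingale. Up to sign, its increment is a sum of $|\Gamma_{z-1}|$ centered geometric variables. Stop it when $|\Gamma_z|>2W$. Until then, the increments have conditional Laplace transform at most $e^{CW\vartheta^2}$ for $|\vartheta|\le\frac12$. Apply Doob's inequality with $\vartheta=\pm c\log n/\sqrt{tW}$ and $c$ small. With probability at least $1-2e^{-c'\log^2n}$, the stopped martingale stays within $\sqrt{tW}\log n$ of zero for $t$ steps. As $\sqrt{tW}\log n\le W$, it has not been stopped on this event.
\end{proof}

Let $\W=\{(\ell,s):|\ell|,|s|\le n^4\}$. For $N\le n$, a path attaining $Y_N$ has its rows in $[-n,n]$, because its total gain is non-negative and each step gains at most one. By Lemma~\ref{lem:col} with $W=4n^2$, w.o.p.\ all such paths stay in $\W$.

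We say that $H(\alpha)$ holds if, for every $\epsilon>0$ and uniformly in $N\le n$,
\[
|Y_N-\rho N|\le n^\epsilon(1+\theta N)^\alpha\qquad\text{w.o.p.}
\]

\begin{lemma}\label{lem:base}
We have $\rho\le8\theta$, and $H(1)$ holds.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:X} and~\eqref{eq:tail} if $\lambda<1$, and trivially otherwise, $X_N\le8\theta N+\log^2n$ w.o.p. Cut a path attaining $Y_N$ at a time when its row is lowest. That row is at most $0$, and all partial gains of the remaining piece are non-negative. A union bound over the time of the cut and the cells of $\W$ gives $Y_N\le8\theta N+\log^2n$ w.o.p. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:UD}
Assume $H(\alpha)$, fix $\epsilon>0$, and let $g(t)=\lceil n^\epsilon(1+\theta t)^\alpha\rceil$. For any given $\sigma$, w.o.p.\ the following holds for all $0\le j\le t\le n-x$ and all starting cells in $\W$ at time $x\ge0$.
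\begin{itemize}
\item[\rm(U)] Every $\sigma$-path gains at most $\rho j+g(t)-1$ in its first $j$ steps.
\item[\rm(D)] Every $\sigma$-path of maximal gain over $t$ steps gains at least $\rho j-g(t)+1$ in its first $j$ steps.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shift} and a union bound, $H(\alpha)$ gives (U), even with $g(t)/2$ in place of $g(t)$. For (D) we may likewise assume that $x=0$, $\sigma=0$, and the starting cell is $(0,0)$. W.o.p., an optimal path stays in $\W$ and gains at least $\rho t-g(t)/2$. Its last $t-j$ steps contribute at most $\rho(t-j)+g(t)/2-1$.
\end{proof}

We will mostly use the configuration
\[
\sigma_*(z)=\lfloor\rho z\rfloor-\lfloor\rho(z-1)\rfloor\in\{0,1\},
\]
whose sum over any $j$ consecutive sites is within $1$ of $\rho j$. For $\sigma_*$-paths, (U) says that the row rises by at most $g(t)$ in $t$ steps. Similarly, (D) provides a path whose row stays within $g(t)$ of its initial value for $t$ steps. We call such a path \emph{level}.

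\subsubsection*{Improving the exponent}

\begin{proposition}\label{prop:boot}
Let $\frac12<\alpha\le1$ and $\beta=\frac{1+\alpha}{1+2\alpha}$. Then $H(\alpha)$ implies $H(\alpha')$, where $\alpha'=\frac12+\beta(\alpha-\frac12)$.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$ and $N\le n$, and let $L=1+\theta N$. The main task is to show that
\begin{equation}\label{eq:conc}
|Y_N-\E Y_N|\le Cn^{2\epsilon}L^{\alpha'}\qquad\text{w.o.p.}
\end{equation}
Set
\[
b=L^\beta,\qquad t=\lceil b/\theta\rceil,\qquad g=g(t),\qquad \bar g=g(N).
\]
If $t\ge N$, then $L\le L^{3/4}+2$. So $L$ is bounded, and~\eqref{eq:conc} follows from $H(\alpha)$. Assume now that $t<N$. Then
\[
n^\epsilon b^\alpha\le g\le4n^\epsilon b^\alpha,\qquad g\le\bar g\le2n^\epsilon L^\alpha,\qquad N/t\le L/b .
\]

\emph{Step 1: the setting.} We work with $\sigma_*$-paths. Let $Z_y$ be the set of cells that can be reached at time $y$ from $(0,0)$ at time $0$. For a set $Z$ of cells at time $y$, let $M(Z)$ be the highest row that can be reached from $Z$ at time $N$. The variable $Y=M(Z_y)$ does not depend on $y$, and it has the law of $Y_N-\lfloor\rho N\rfloor$.

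Split $(0,N]$ into blocks of length $t$, the last one possibly shorter. Fix a block $(x,y]$. Let $\xi'$ be obtained from $\xi$ by resampling the stacks in this block, and define $Z'_y$ from $\xi'$. We claim that
\begin{equation}\label{eq:repair}
M\big(Z'_y+(-3gt,\,16g)\big)\ge M(Z_y)\qquad\text{w.o.p.}
\end{equation}

To prove it, assume the conclusions of Lemmas~\ref{lem:col} and~\ref{lem:UD} for both $\xi$ and $\xi'$. Let $(\ell_z,s_z)$ be a path of $\xi$ attaining $Y$, which we call the \emph{target}. It is level, so $|s_z|\le\bar g$, and Lemma~\ref{lem:col} gives $|\ell_z|\le3N\bar g$.

All paths considered below have rows $O(\bar g)$ and start in columns $O(N\bar g)$. So Lemma~\ref{lem:col} applies to them with $W=CN\bar g$. Since $b^{1+2\alpha}=L^{1+\alpha}$,
\[
\frac{W\log^2n}{g^2t}\le\frac{2CL^{1+\alpha}\log^2n}{n^{\epsilon}\,b^{1+2\alpha}}\le1 .
\]
Hence, if such a path has rows in $[s_-,s_+]$ during $t$ steps, then
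\begin{equation}\label{eq:speed}
\text{its column changes by an amount in }\big[t(s_--g),\ t(s_++2g)\big].
\end{equation}

\emph{Step 2: crossing the resampled block.} Suppose first that $y=N$. Follow the target up to time $x$, and then a level path of $\xi'$. We end in a row at least $s_x-g\ge s_N-2g$, which gives~\eqref{eq:repair}.

Now let $y=x+t<N$. By (U), the rows of the target on $[x,y]$ lie in $[s_y-g,\,s_x+g]$. By~\eqref{eq:speed}, its average speed $v=(\ell_y-\ell_x)/t$ lies in $[s_y-2g,\,s_x+3g]$. So $s^*=\min\{s_x,\lfloor v\rfloor\}$ satisfies
\[
s^*\ge s_y-2g,\qquad 0\le v-s^*\le3g .
\]
Follow the target up to time $x$, and then a level path of $\xi'$ started from $(\ell_x,s^*)$. This is allowed because $s^*\le s_x$. By~\eqref{eq:speed}, we reach a cell of $Z'_y$ with column in $[\ell_y-5gt,\,\ell_y+3gt]$ and row at least $s_y-3g$. After translation by $(-3gt,16g)$, its column $\ell'$ lies in $[\ell_y-8gt,\,\ell_y]$, and its row is at least $s_y+13g$.

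\emph{Step 3: catching the target.} After time $y$ the stacks $\xi$ and $\xi'$ agree. Take a level path $(\ell'_z,s'_z)$ started from $(\ell',s_y+13g)$ at time $y$, and run it until time $\min\{y+t,N\}$. Its rows are at least $s_y+12g$, while those of the target are at most $s_y+g$. If $y+t\ge N$, this proves~\eqref{eq:repair}. Otherwise, by~\eqref{eq:speed},
\[
\ell'_{y+t}\ge\ell_y-8gt+t(s_y+11g)=\ell_y+t(s_y+3g)\ge\ell_{y+t}.
\]
Let $z\ge y$ be the first time with $\ell'_z\ge\ell_z$. If $z=y$, the two paths are in the same column and the new one has the higher row.

If $z>y$, then $\ell'_{z-1}<\ell_{z-1}$, so $\sR_z(u'_z)\le\sR_z(u_z)$. Lower both $\ell'_z$ and $s'_z$ by $\ell'_z-\ell_z$. The step still satisfies~\eqref{eq:step}. It now leads to column $\ell_z$ and row $\ell_z-\sR_z(u'_z)\ge s_z$.

In both cases the new path can follow the target from then on. This proves~\eqref{eq:repair}.

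\emph{Step 4: the martingale.} Let $\Phi(Z)=\E M(Z)$ for deterministic $Z$. By Lemma~\ref{lem:shift}, $\Phi(Z+(-3gt,16g))=\Phi(Z)+16g$. Also,
\[
\E[Y\mid\F_y]=\Phi(Z_y),\qquad \E[Y\mid\F_x]=\E[\Phi(Z'_y)\mid\F_y].
\]
The left side of~\eqref{eq:repair} is always at least $-n$, and the right side is at most $n$. So
\[
\E[Y\mid\F_y]-\E[Y\mid\F_x]\le16g+2n\,\Pb\big(\eqref{eq:repair}\text{ fails}\mid\F_y\big).
\]
By Markov's inequality, this is at most $17g$ w.o.p. Exchanging $\xi$ and $\xi'$ gives the same bound for the opposite difference.

Thus the Doob martingale of $Y$ along the blocks has at most $2L/b$ increments. Each is bounded by $2n$ always, and by $17g$ w.o.p. Truncating them at $17g$ and recentering changes their sum by less than $1$ w.o.p. Azuma's inequality gives
\[
|Y-\E Y|\le n^\epsilon g\sqrt{L/b}\le4n^{2\epsilon}L^{1/2}b^{\alpha-1/2}=4n^{2\epsilon}L^{\alpha'}\qquad\text{w.o.p.},
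\]
which is~\eqref{eq:conc}.

\emph{Step 5: the mean.} Take $n=2N$. W.o.p., a path attaining $Y_{2N}$ is in $\W$ at time $N$. Then $Y_{2N}$ is at most $Y_N$ plus the maximum of $|\W|$ copies of $Y_N$. By~\eqref{eq:conc},
\[
\E Y_{2N}\le2\,\E Y_N+CN^{2\epsilon}(1+\theta N)^{\alpha'}\qquad\text{for all }N\ge1 .
\]
Apply this to $N,2N,4N,\dots$ and use $\alpha'\le\frac56$. We obtain
\[
0\le\rho N-\E Y_N\le C\sum_{j\ge0}2^{-j}(2^jN)^{2\epsilon}(1+2^j\theta N)^{\alpha'}\le C'N^{2\epsilon}L^{\alpha'} .
\]
Together with~\eqref{eq:conc}, and since $\epsilon$ is arbitrary, this proves $H(\alpha')$.
\end{proof}

Since $\beta\le\frac34$, Lemma~\ref{lem:base} and Proposition~\ref{prop:boot} give $H(\alpha)$ for values of $\alpha$ arbitrarily close to $\frac12$. The factor $n^\epsilon$ absorbs the difference, so $H(\frac12)$ holds.

\subsubsection*{Back to the walks}

We now prove Theorem~\ref{thm:quant}. Use Lemma~\ref{lem:UD} with $\alpha=\frac12$, and let $g=g(n)$.

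Stabilize one walk per site in $\{1,\dots,n\}$, and let $j\le n$ be the number of exits on the left. The odometer defines a $\sigma$-path, with $\sigma\equiv1$, which starts from $(j,j)$ and has gain $S_n$. By (U), $S_n\le\rho n+g$ w.o.p.

For the lower bound, stabilize $\sigma_*$ in $\{1,\dots,n\}$. W.o.p.\ there is a level path from $(g,g)$. Its rows are non-negative, so $u\ge0$ and $\ell_n\ge0$. The path assumes $\ell_0-s_0=0$ arrivals from site $0$ and $\ell_n$ arrivals from site $n+1$. Omitting the latter can only lower $h_u(n)$, so $u$ is a supersolution. By Lemma~\ref{lem:lap}, at most $g$ walks exit on the left.

The mirror image of $\sigma_*$ satisfies the same bound on partial sums. So w.o.p.\ at most $g$ walks exit on the right. By Lemma~\ref{lem:dom}, $S_n\ge\rho n-1-2g$ w.o.p.

Comparing with~\eqref{eq:dd} shows that $\rho=\zeta_c$. As $\epsilon$ is arbitrary, Theorem~\ref{thm:quant} follows.

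In the next section we need the same estimate for $X_n$.

\begin{proposition}\label{prop:X}
For every $\epsilon>0$, w.o.p.\ $|X_n-\zeta_cn|\le n^\epsilon\sqrt{1+\theta n}$.
\end{proposition}

\begin{proof}
The upper bound follows from $X_n\le Y_n$. For the lower bound, let $N_0=\lceil1/\theta\rceil$ and $n_0=4gN_0$. By~\eqref{eq:one}, $\Pb(X_{N_0}\ge1)\ge\frac12$. By concatenation, $X_{n_0}$ dominates a binomial variable with parameters $4g$ and $\frac12$. So $X_{n_0}\ge g$ w.o.p.

If $n_0<n$, extend a path attaining $X_{n_0}$ by a path of maximal gain on $[n_0,n]$. By Lemma~\ref{lem:shift} and (D), w.o.p.\ its row at time $n_0+j$ is at least $\rho j\ge0$ for every $j$. Hence $X_n\ge\rho(n-n_0)$ w.o.p., and this is trivial if $n_0\ge n$. Finally, $\rho n_0\le64g$ by Lemma~\ref{lem:base}.
\end{proof}

\section{Proof of the diffusive limit}\label{sec:limit}

\subsubsection*{Coupling with Brownian motions}

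\begin{lemma}\label{lem:bm}
Let $\Lambda=\lambda^{-1/9}\log\frac1\lambda$. As $\lambda\to0$, uniformly over $1\le k\le\Lambda$ and $1\le n\le\Lambda/\sqrt\lambda$,
\[
\Pb(X_n\ge k)-\Pb\big(\RR_k\le n\sqrt\lambda\big)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $W^1,\dots,W^k$ be independent simple random walks with jump rate one. Run the procedure that defines $\RR_k$, with the trajectories $|B^i_t|$ replaced by $\sqrt\lambda\,|\frac12+W^i_{t/\lambda}|$. Use the same Poisson times to cut both into runs. Stop each of the two systems when all its walks are asleep or one of them exceeds the level $n\sqrt\lambda$.

After rescaling and reversing the direction of the segment, the lattice system is a legal sequence of topplings for $k\delta_n$ on the reflecting segment. The only point to check concerns a run that ends on an occupied site, where the sleep instruction should have no effect. In that case the other walk is declared active, and it wakes up the first one with its next run. So walks declared active are indeed active, and the configuration is stable once all are declared asleep. By Lemma~\ref{lem:X}, the lattice system stays below the level with probability $\Pb(X_n\ge k)$.

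Let $\delta=\sqrt\lambda\log^2\frac1\lambda$ and $J=\lceil\Lambda^2\log^2\frac1\lambda\rceil$. The Koml\'os--Major--Tusn\'ady theorem~\cite{KMT76} couples $W^i$ with a Brownian motion so that their distance at integer times up to $T$ exceeds $C\log T+x$ with probability at most $Ce^{-cx}$. Take $T=\lceil\lambda^{-2}\rceil$, bound the oscillations between integer times, and rescale. Outside an event of probability $O(k\lambda)$, we then have for each $i$:
\begin{itemize}
\item the two trajectories with label $i$ are within $\delta$ of each other up to time $1/\lambda$;
\item their first $J$ runs last at most $1/\lambda$ in total;
\item during these runs, $|B^i|$ exceeds $\Lambda+1$.
\end{itemize}
In particular, both systems stop within $kJ$ runs.

Call a run of the Brownian system \emph{bad} in any of the following cases:
\begin{itemize}
\item it ends within $2\delta$ of $0$;
\item its maximum is within $2\delta$ of the level $n\sqrt\lambda$ or of another walk;
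\item its minimum is positive and within $2\delta$ of another walk.
\end{itemize}
The endpoint, maximum and minimum of a free Brownian motion run for an exponential time of mean one have densities bounded by $\sqrt2$. So, given the past, a run is bad with probability $O(k\delta)$. The probability that one of the first $kJ$ runs is bad is
\[
O(k^2J\delta)=O\big(\lambda^{1/18}\log^8\tfrac1\lambda\big).
\]
If none is bad, then by induction the two systems move the same walks, wake up the same walks, and stop for the same reason.
\end{proof}

\subsubsection*{Existence of the limit}

Let $a(\lambda)=\zeta_c(\lambda)/\sqrt\lambda$. For small $\lambda$ it is bounded away from $0$ and $\infty$, by~\cite{ARS22} or by~\eqref{eq:q} and Lemma~\ref{lem:base}. Take an integer $k$ with
\begin{equation}\label{eq:range}
\lambda^{-1/20}\le k\le\lambda^{-1/9},
\end{equation}
and let $n_\pm=\lfloor(k\pm k^{11/20})/\zeta_c\rfloor$. Note that $\theta n_\pm=O(k)$ and $n_\pm=O(k^{11})$. By Proposition~\ref{prop:X} with small $\epsilon$,
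\[
\Pb(X_{n_-}\ge k)\to0\qquad\text{and}\qquad\Pb(X_{n_+}\ge k)\to1 .
\]
By Lemma~\ref{lem:bm}, $n_-\sqrt\lambda<\RR_k\le n_+\sqrt\lambda$ with probability tending to one. Therefore
\begin{equation}\label{eq:close}
\Pb\Big(\big|k/\RR_k-a(\lambda)\big|\le Ck^{-9/20}\Big)\longrightarrow1
\end{equation}
as $\lambda\to0$, uniformly over $k$ as in~\eqref{eq:range}.

The law of $\RR_k$ does not involve $\lambda$. If $\lambda$ is small and $\lambda^2\le\lambda'\le\lambda$, then $k=\lfloor\lambda^{-1/9}\rfloor$ satisfies~\eqref{eq:range} for both $\lambda$ and $\lambda'$. The two events in~\eqref{eq:close} then intersect, so
\[
|a(\lambda)-a(\lambda')|\le C\lambda^{1/20}.
\]
Summing along $\lambda,\lambda^2,\lambda^4,\dots$ shows that $a(\lambda)$ has a limit $\kappa>0$, and that $|a(\lambda)-\kappa|\le C\lambda^{1/20}$. Taking $\lambda=k^{-10}$ in~\eqref{eq:close} shows that $k/\RR_k\to\kappa$ in probability.

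\section{Bounds on the constant}\label{sec:kappa}

In this section we complete the proof of Theorem~\ref{thm:main}. Recall that $\cosh\gamma=1+\lambda$, so $\gamma\sim\sqrt{2\lambda}$.

\subsubsection*{Lower bound}

We use a greedy path, in the spirit of~\cite{RS12,HJJ24}. The first time $T$ with $X_T\ge1$ is a stopping time for $(\F_x)$. Restart at time $T$ from a cell that attains $X_T$, and repeat. By Lemma~\ref{lem:shift} and the renewal theorem, $\zeta_c=\rho\ge1/\E T$. By~\eqref{eq:one},
\[
\gamma\,\E T=\gamma\sum_{N\ge0}\frac{\cosh(\gamma/2)}{\cosh((N+\frac12)\gamma)}\longrightarrow\int_0^\infty\frac{dx}{\cosh x}=\frac\pi2 .
\]
Hence $\kappa\ge2\sqrt2/\pi>0.9$.

\subsubsection*{Upper bound}

On an interval of $j-1$ sites,
\[
\det\Delta=2^{1-j}j,\qquad\det(\Delta+\lambda I)=2^{1-j}\,\frac{\sinh(j\gamma)}{\sinh\gamma}.
\]
Let $V=\{1,\dots,n\}$ and $|A|=k$. Let $j_0,\dots,j_k$ be the distances between consecutive points of $A\cup\{0,n+1\}$. Then~\eqref{eq:det2} reads
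\[
\Pb(\eta=A)\le\frac1{2\lambda(n+1)}\prod_{i=0}^k\frac{2\lambda j_i^2\sinh\gamma}{\sinh(j_i\gamma)} .
\]
Since $j_0+\dots+j_k=n+1$, summing over $A$ gives
\[
\Pb(S_n=k)\le\frac{e^{2\gamma(n+1)}\,\Theta^{k+1}}{2\lambda(n+1)},\qquad\text{where}\quad
\Theta=\sum_{j\ge1}\frac{2\lambda j^2\sinh\gamma}{\sinh(j\gamma)}\,e^{-2\gamma j}.
\]
When $\Theta<1$, this and~\eqref{eq:dd} give $\zeta_c\le2\gamma/\log(1/\Theta)$. As $\lambda\to0$,
\[
\Theta\longrightarrow\int_0^\infty\frac{x^2e^{-2x}}{\sinh x}\,dx=4\sum_{j\ge1}\frac1{(2j+1)^3}<0.2073 .
\]
Hence $\kappa\le2\sqrt2/\log(1/0.2073)<1.8$.

\section{Two dimensions}\label{sec:two}

We now prove Theorem~\ref{thm:two}. Let $g=q(\lambda)/\lambda$. This is the value at the origin of the Green function of the walk killed at rate $\lambda$:
\[
g=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\frac{dx\,dy}{\lambda+1-\frac12(\cos x+\cos y)}=\frac1\pi\log\frac1\lambda+O(1).
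\]
In view of~\eqref{eq:q}, it is enough to show that, for small $\lambda$,
\begin{equation}\label{eq:goal}
\zeta_c\le(1+\delta)\,q,\qquad\text{where}\quad\delta=4\sqrt{\frac{\log g}{g}} .
\end{equation}

Let $V$ be a box of side $n$, with $N=n^2$ sites. The eigenvalues $\mu_1\le\dots\le\mu_N$ of $\Delta_V$ are the numbers
\[
\sin^2\frac{\pi a}{2(n+1)}+\sin^2\frac{\pi b}{2(n+1)}\ge\frac{a^2+b^2}{4N},\qquad1\le a,b\le n .
\]
At most $r$ pairs satisfy $a^2+b^2\le r$, so $\mu_j\ge j/(4N)$. Also, killing the walk outside $V$ can only decrease the Green function, so
\[
\sum_j\frac\lambda{\lambda+\mu_j}=\lambda\operatorname{tr}(\Delta_V+\lambda I)^{-1}\le qN .
\]

If $|A|=k$, Cauchy's interlacing theorem gives
\[
\det(I+\lambda G_{V\setminus A})\ge\prod_{j>k}(1+\lambda/\mu_j).
\]
Expanding a determinant in principal minors gives, for $z=1+\delta$,
\[
\sum_{|A|=k}(z\lambda)^k\det(G_V|_A)\le\det(I+z\lambda G_V)=\prod_j(1+z\lambda/\mu_j).
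\]
Substituting both bounds in~\eqref{eq:det2},
\begin{align*}
\Pb(S(V)=k)&\le z^{-k}\prod_{j=1}^N\Big(1+\frac{\delta\lambda}{\lambda+\mu_j}\Big)\prod_{j=1}^k\Big(1+\frac\lambda{\mu_j}\Big)\\
&\le z^{-k}e^{\delta qN}\prod_{j=1}^k\Big(1+\frac{4\lambda N}j\Big).
\end{align*}
The last product is the coefficient of $x^k$ in $(1-x)^{-4\lambda N-1}$. Taking $x=g/(1+g)$, we get
\[
\Pb(S(V)=k)\le\Big(\frac{1+1/g}{1+\delta}\Big)^ke^{\delta qN}(1+g)^{4\lambda N+1}.
\]

For small $\lambda$ we have $1/g<\delta<1$, so this bound decreases in $k$. Recall that $q=\lambda g$, and that $(1+\delta)\log(1+\delta)-\delta\ge\delta^2/3$. Summing over $k\ge(1+\delta)qN$,
\[
\Pb\big(S(V)\ge(1+\delta)qN\big)\le N(1+g)\exp\Big\{\lambda N\Big(-\frac{g\delta^2}3+2+4\log(1+g)\Big)\Big\}.
\]
Since $g\delta^2/3=\frac{16}3\log g$, the exponent is negative for small $\lambda$, and the right side vanishes as $N\to\infty$. By~\eqref{eq:crit}, this proves~\eqref{eq:goal} and Theorem~\ref{thm:two}.

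\end{document}
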